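\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arccot}{arccot}

\begin{document}

\title[Convex self-similar solutions for the Muskat equation]{The global branch of convex self-similar solutions for the Muskat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
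For every $s>0$, the Muskat equation has exactly one even convex self-similar solution issued from the corner of slope $s$. These solutions are smooth and strictly convex for $t>0$. They form a real analytic curve, with no fold and no symmetric bifurcation, which continues the small solutions of Garc\'ia-Ju\'arez, G\'omez-Serrano, Nguyen and Pausader to all slopes. For small $s$, uniqueness holds with no assumption of convexity, symmetry or size.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Muskat problem}
Consider two fluids of equal viscosity that fill a planar porous medium and move by Darcy's law, the heavier one lying below. If their interface is the graph of $f(\cdot,t)$, then in suitable units $f$ solves the \emph{Muskat equation} \cite{CG}
\begin{equation}\label{Muskat}
\p_tf=\frac1\pi\int_\R\frac{\p_x\Delta_\alpha f}{1+(\Delta_\alpha f)^2}\,d\alpha,\qquad \Delta_\alpha f(x)=\frac{f(x)-f(x-\alpha)}{\alpha}.
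\end{equation}
The dilations $\lambda^{-1}f(\lambda x,\lambda t)$ preserve both the equation and the slope, and the size of the slope matters, since a steep graph can overturn \cite{CCFGL}. Global solutions are known for data that are small in critical norms \cite{AN,CCGS}, for slopes below $1$ \cite{Cam} and, in the weak sense, for monotone data \cite{DLL}. The local theory of \cite{XCCHN} allows corners whose one-sided slopes have product greater than $-1$. For the corner $s|x|$ this means $s<1$.

\subsection{Main result}
If $f$ grows like $s|x|$, the integral in \eqref{Muskat} diverges by a constant. Following \cite{GGNP}, we use instead the equation for the slope $h=\p_xf$,
\begin{equation}\label{Slope}
\p_th=\cN(h):=\frac1\pi\int_\R\frac{\Delta_\alpha\p_xh}{1+(\Delta_\alpha f)^2}\,d\alpha-\frac2\pi\int_\R\frac{(\Delta_\alpha h)^2\,\Delta_\alpha f}{(1+(\Delta_\alpha f)^2)^2}\,d\alpha,
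\end{equation}
with principal values at $0$ and $\infty$. The function $k(x/t)$ solves \eqref{Slope} when
\begin{equation}\label{Profile}
xk'+\cN(k)=0.
\end{equation}
Let $X=L^2(\R,\langle x\rangle^2dx)$. Let $\cK$ be the space of real functions $k$ with $k'\in X$ and $k(-\infty)=-k(+\infty)$. We call $s=k(+\infty)$ the \emph{slope} of $k$. A \emph{profile} is an element of $\cK$ that solves \eqref{Profile} almost everywhere. Every odd bounded solution with $k'\in L^2$ is a profile (Lemma \ref{LemCauchy}). We say that $k\in\cK$ is \emph{almost monotone} if it is odd and
\begin{equation}\label{AM}
\|k\|_{L^\infty}\cdot\sup_{x\le y}\big(k(x)-k(y)\big)\le\frac12 .
\end{equation}
This includes all odd nondecreasing $k\in\cK$, which correspond to even convex interfaces.

\begin{theorem}\label{Main}
For every $s>0$ there is exactly one odd nondecreasing profile $k_s$ of slope $s$. It has the following properties.
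\begin{enumerate}
\item[(i)] $k_s$ is smooth, $k_s'>0$ everywhere, and
\[
\lim_{|x|\to\infty}x^2k_s'(x)=\frac{2s}{\pi(1+s^2)}.
\]
\item[(ii)] With $k_0=0$ and $k_{-s}=-k_s$, the map $s\mapsto k_s'$ is real analytic from $\R$ to $X$. At every $k_s$, the linearization of \eqref{Profile} among odd functions of fixed slope is invertible. The curve $\{k_s\}_{s\in\R}$ is an open and closed subset of the set of odd profiles, for the norm $\|k'\|_X$.
\item[(iii)] $k_s$ is the only almost monotone profile of slope $s$.
\item[(iv)] There is $s_0>0$ such that, for $0<s<s_0$, $k_s$ is the only profile of slope $s$.
\end{enumerate}
\end{theorem}

The proof of uniqueness also applies to solutions that are not self-similar. Write $h_s(x,t)=k_s(x/t)$.

\begin{theorem}\label{Stab}
Let $s>0$ and $g\in C^1((0,t_*);L^2)$. Assume that $h=h_s+\p_xg$ solves \eqref{Slope} and is almost monotone at each time in $(0,t_*)$. Then $\|g(t)\|_{L^2}$ is nonincreasing. In particular, $h=h_s$ if $g(t)\to0$ in $L^2$ as $t\to0$. If $t_*=\infty$, the rescaled perturbation $t^{-1}g(tx,t)$ is $O(t^{-3/2})$ in $L^2$ as $t\to\infty$.
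\end{theorem}

\begin{remark}
$(i)$ For large $s$ we do not prove uniqueness among all profiles. Any further odd profile must violate \eqref{AM} and be disconnected from the curve. $(ii)$ We do not claim that \eqref{AM} is propagated in time. $(iii)$ Corners with $k(-\infty)\ne-k(+\infty)$ are not considered.
\end{remark}

The closest earlier work is that of Garc\'ia-Ju\'arez, G\'omez-Serrano, Nguyen and Pausader \cite{GGNP}. They constructed a $C^1$ curve of odd profiles for $|s|\ll1$, unique in a small $H^1$ ball, and followed it numerically up to $s=7$. By Theorem \ref{Main}(iii), their small solutions are the $k_s$. Small corners without symmetry were treated in \cite{GGHP}. Self-similar solutions were also found in three dimensions \cite{Na} and with surface tension \cite{AP,WY}. All these constructions perturb a flat interface.

Our proof rests on two sign properties of even convex graphs that hold at every slope. The Muskat operator is dissipative in $L^2$ on differences of such graphs (Lemma \ref{LemQ}), and such a graph cannot solve \eqref{Profile} if its curvature vanishes somewhere, unless it is flat (Lemma \ref{LemGeo}). The second property preserves convexity along the curve, and the first allows a convex profile to be continued.

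This way of proving convexity by deformation is in the spirit of Caffarelli and Friedman \cite{CF}. Symmetrization in $L^2$ estimates for differences is standard, see for instance \cite{Zl}. Signed kernels for the slope were obtained by integration by parts in \cite{Cam}, and we use a similar device for the curvature. The identity behind Theorem \ref{Main}(iv) is a relative version of the logarithmic $L^2$ identity of \cite{CCGS}.

\subsection{Outline of the paper}
Section \ref{SecNot} fixes notation. In Section \ref{SecRed} we write \eqref{Profile} as a singular integral equation for $k'$ and reduce Theorem \ref{Main}(i)--(iii) to three lemmas. These are proved in Section \ref{SecQuant}. Section \ref{SecLast} proves Theorem \ref{Main}(iv) and Theorem \ref{Stab}.

\section{Notations}\label{SecNot}

\subsection{General notations}
We write $\|\cdot\|_p$ for the $L^p(\R)$ norm, $H$ for the Hilbert transform with kernel $1/(\pi(x-y))$, and $\mathsf M$ for the Hardy--Littlewood maximal operator. We fix an even $\chi\in C_c^\infty$ equal to $1$ near $0$, and set $\chi_R=\chi(\cdot/R)$ and $F(t)=(1+t^2)^{-1}$. To a real $k\in L^\infty$ we associate
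\[
\varphi=k',\quad f(x)=\int_0^xk,\quad z(x)=x+if(x),\quad P=1+ik,\quad D(x,y)=\frac{f(x)-f(y)}{x-y}.
\]
An element of $\cK$ is determined by $\varphi$, and its slope is $s=\frac12\int\varphi$. By Cauchy--Schwarz,
\begin{equation}\label{Basic}
|k(x)-k(y)|\le|x-y|^{\frac12}\|\varphi\|_2,\qquad |k(x)-s\sgn x|\lesssim\langle x\rangle^{-\frac12}\|\varphi\|_X.
\end{equation}
Hence $\varphi\mapsto k$ is compact from $X$ to $L^\infty$. The embedding $X\subset H^{-1}$ is also compact.

\subsection{Algebra of Cauchy operators}
We set
\[
T\psi(x)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{\psi(y)\,dy}{z(x)-z(y)},\qquad \cT_j\psi=P^j\,T(P^{-j}\psi),
\]
and write $T[k]$, $\cT_j[k]$ when the dependence on $k$ matters. We use the theorem of Coifman, McIntosh and Meyer \cite{CMM}: the truncations of $T$ are bounded on $L^2$ in terms of $\|k\|_\infty$ only, and for $\psi\in L^2$ they converge in $L^2$ and almost everywhere.

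If $k$ is complex with $\|\Im k\|_\infty<1/2$, then $z$ is a bi-Lipschitz parametrization of a Lipschitz graph, so the bound persists. The truncations are holomorphic in $k$. By Vitali's theorem and Cauchy's estimates, $k\mapsto\cT_j[k]$ is therefore real analytic from $L^\infty$ to the bounded operators on $L^2$, and Lipschitz on bounded sets.

If $\psi/P\in H^1$, integration by parts gives
\begin{equation}\label{DerT}
(T\psi)'=P\,T\big((\psi/P)'\big).
\end{equation}
Consequently, for $\varphi,\psi\in H^1$,
\begin{equation}\label{DerTj}
(\cT_j\psi)'=\cT_{j+1}\psi'+ij\frac\varphi P\,\cT_j\psi-i(j+1)\cT_{j+1}\Big(\frac\varphi P\psi\Big).
\end{equation}

\section{Reduction to a continuity argument}\label{SecRed}

\subsection{Analysis of the singular integral structure}
We define
\begin{equation}\label{DefuB}
\begin{split}
u(x)&=-\frac1\pi\int_0^\infty\big\{F(\Delta_\alpha f(x))-F(\Delta_{-\alpha}f(x))\big\}\frac{d\alpha}\alpha,\\
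B(x,y)&=\Im\frac{P(x)}{z(x)-z(y)}=\frac1{|z(x)-z(y)|^2}\int_x^y(y-t)\varphi(t)\,dt.
\end{split}
\end{equation}

\begin{lemma}\label{LemCauchy}
Let $k\in\cK$, or let $k$ be odd and bounded with $\varphi\in L^2$. Then
\begin{gather}
\cN(k)=-u\varphi-\Re\cT_2\varphi,\qquad u'=-\Im(P^{-1}\cT_2\varphi),\label{Ncauchy}\\
\cN(k)=\lim_{R\to\infty}\frac1\pi\p_x\int_\R B(x,y)\chi_R(y)\,dy\quad\text{in }L^2_{loc}.\label{Ndiv}
\end{gather}
In the first case $\|u\|_\infty\lesssim\|\varphi\|_X$. In the second case, if $k$ solves \eqref{Profile}, then $k\in\cK$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LemCauchy}]
We have $|F(a)-F(b)|\le\min\{|a-b|,|a+b|\}$. By \eqref{Basic} or by oddness,
\[
|\Delta_\alpha f-\Delta_{-\alpha}f|\lesssim\alpha^{\frac12}\|\varphi\|_{L^2(x-\alpha,x+\alpha)},\qquad|\Delta_\alpha f+\Delta_{-\alpha}f|\le C\alpha^{-1}(|x|+\alpha^{\frac12}),
\]
where $C\lesssim\|\varphi\|_X$ if $k\in\cK$. Thus $u$ is well defined, and splitting the integral at $\alpha=\langle x\rangle/2$ gives the stated bound. The same estimates show that $\Re T\chi_R\to-u$ locally uniformly. Since $(\chi_R/P)'\to-i\varphi/P^2$ in $L^2$, \eqref{DerT} gives the formula for $u'$, and also
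\[
\p_x\Im(P\,T\chi_R)\longrightarrow-u\varphi-\Re\cT_2\varphi\quad\text{in }L^2_{loc}.
\]
The first term of $\cN(k)$ equals $-u\varphi-\Re T\varphi$. The second one is
\[
-\frac1\pi\Im\int_\R\frac{(P(x)-P(y))^2}{P(y)}\,\p_y\frac1{z(x)-z(y)}\,dy=\Re T\varphi-\Re\cT_2\varphi,
\]
by integration by parts. This proves \eqref{Ncauchy} and \eqref{Ndiv}. Finally, an odd solution has $(x-u)\varphi\in L^2$ and $|u(x)|\le|x|^{1/2}\|u'\|_2$, so $\varphi\in X$.
\end{proof}

The profile equation now reads
\begin{equation}\label{Eq}
\cL_2\varphi=0,\qquad\text{where}\quad\cL_j\psi:=(x-u)\psi-\Re\cT_j\psi\quad\text{for real }\psi.
\end{equation}

\subsection{Study of the linear equation}
As in \cite{GGNP}, we multiply by $1+k^2$ to isolate the leading part:
\[
(1+k^2)\cL_j=b-H-\cR_j,\qquad b=(1+k^2)(x-u),\qquad\cR_j=(1+k^2)\Re\cT_j-H.
\]
The kernel of $\cR_j$ is $(x-y)^{-1}$ times a smooth function of $(k(x),k(y),D)$ that vanishes when its three arguments agree.

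Let $\mu(r)=\sup_{|x-y|\le r}|k(x)-k(y)|$, and let $\tilde k$ be a mollification of $k$ at scale $r$. Then $\cR_j[k]-\cR_j[\tilde k]$ has norm $O(\mu(r))$ on $L^2$. The kernel of $\cR_j[\tilde k]$ is $O(\min\{r^{-1},|x-y|^{-1}\})$, so this operator is Hilbert--Schmidt from $X$ to $L^2$. Therefore $\cR_j:X\to L^2$ is compact for $k\in\cK$, and
\begin{equation}\label{Rbound}
\|\cR_j\psi\|_2\le C(j,\|k\|_\infty)\big(\mu(r)\|\psi\|_2+r^{-\frac12}\|\psi\|_1\big).
\end{equation}
Since $H$ is an antisymmetric isometry, we have for $\psi\in X$
\begin{equation}\label{Comm}
\|b\psi\|_2^2+\|\psi\|_2^2=\|b\psi-H\psi\|_2^2+\frac1\pi\iint\frac{b(x)-b(y)}{x-y}\psi(x)\psi(y)\,dxdy.
\end{equation}
We also record that
\begin{equation}\label{bprime}
b'=(1+k^2)(1-u')+2k(x-u)\varphi.
\end{equation}

\begin{lemma}\label{LemCoer}
If $k\in\cK$ and $\|\varphi\|_X\le M$, then for all $\psi\in X$,
\[
\|\psi\|_X\le C(j,M)\big(\|\cL_j\psi\|_2+\|\psi\|_{H^{-1}}\big).
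\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LemCoer}]
Otherwise there are $k_n,\psi_n$ with $\|k_n'\|_X\le M$, $\|\psi_n\|_X=1$, $\psi_n\rightharpoonup0$ in $X$ and $\cL_j[k_n]\psi_n\to0$ in $L^2$. By \eqref{bprime}, $b_n'$ is bounded in $L^\infty+L^2$. Along a subsequence, $k_n$ converges uniformly to an element of $\cK$, and $b_n$ converges locally uniformly. The operators $\cR_j[k_n]$ converge in norm to a compact one, so $b_n\psi_n-H\psi_n\to0$ in $L^2$.

The kernel in \eqref{Comm} is $O(1+|x-y|^{-1/2})$. For $\delta<1$, the region $|x-y|<\delta$ contributes $O(\delta^{1/2})$. The rest of the region $\max\{|x|,|y|\}>R$ contributes $O(\delta^{-1/2}R^{-1/2})$. On what remains the kernels converge uniformly, so that contribution tends to $0$. Hence $\|b_n\psi_n\|_2+\|\psi_n\|_2\to0$. As $u_n$ is bounded, this contradicts $\|\psi_n\|_X=1$.
\end{proof}

\begin{lemma}\label{LemReg}
A profile with $\|\varphi\|_X\le M$ satisfies $\|\varphi^{(m)}\|_X\le C(m,M)\|\varphi\|_X$ for all $m\ge1$.
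\end{lemma}

\begin{proof}[Proof of Lemma \ref{LemReg}]
For $0<\varepsilon\le1$, write $v^\varepsilon=v(\cdot+\varepsilon)$ and $\delta v=(v^\varepsilon-v)/\varepsilon$. By translation invariance,
\begin{equation}\label{DQ}
\cL_j\delta\psi=\delta(\cL_j\psi)+(\delta u-1)\psi^\varepsilon+\varepsilon^{-1}\Re\big(\cT_j[k^\varepsilon]-\cT_j[k]\big)\psi^\varepsilon.
\end{equation}
Let $N=\|\delta\varphi\|_X$. We have $\|\delta k\|_2+\|\delta u\|_2\lesssim1$, and \eqref{Ncauchy} gives $\|\delta u'\|_2\lesssim N+\|\delta k\|_\infty$. Using $\|v\|_\infty^2\le\|v\|_2\|v'\|_2$, we get $\|\delta k\|_\infty+\|\delta u\|_\infty\lesssim1+N^{1/2}$. Then \eqref{DQ} and Lemma \ref{LemCoer} give $N\lesssim(1+N^{1/2})\|\varphi\|_2$. This proves the case $m=1$.

Assume the result up to some $m\ge1$. By \eqref{DerTj}, each $\cT_j$ is bounded on $H^n$ for $0\le n\le m$. So $u'\in H^m$, and $k,u$ are Lipschitz. Differentiating \eqref{Eq} $m$ times with \eqref{DerTj} gives $\|\cL_{m+2}\varphi^{(m)}\|_{H^1}\lesssim\|\varphi\|_{H^m}$. Now \eqref{DQ} with $\psi=\varphi^{(m)}$ and Lemma \ref{LemCoer} give the result for $m+1$.
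\end{proof}

Let $X_e$ be the even part of $X$ and $L^2_o$ the odd part of $L^2$. Odd profiles of slope $s$ are the solutions of
\begin{equation}\label{Phi}
\Phi(\varphi)=(0,s),\qquad\Phi:X_e\to L^2_o\times\R,\quad\Phi(\varphi)=\Big(x\varphi+\cN(k),\ \frac12\int_\R\varphi\Big).
\end{equation}

\begin{lemma}\label{LemFred}
The map $\Phi$ is real analytic, and $d\Phi(\varphi)$ is Fredholm of index $0$ for every $\varphi\in X_e$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LemFred}]
Here $u(0)=0$. The bilinear map $(v,\varphi)\mapsto\varphi\int_0^xv$ is bounded from $L^2\times X$ to $L^2$. For fixed $\varphi$ it is compact in $v$, by Arzel\`a--Ascoli and dominated convergence. Analyticity thus follows from \eqref{Ncauchy}. Since $\varphi\mapsto k$ is compact too, $d\Phi(\varphi)$ is a compact perturbation of $(\cL_2,0)$. By Lemma \ref{LemCoer} it is semi-Fredholm, so its index does not depend on $\varphi$.

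At $\varphi=0$ we have $d\Phi(0)\psi=(x\psi-H\psi,\frac12\int\psi)$. On the Fourier side, inverting this operator means finding $\widehat\psi\in H^1(0,\infty)$ with prescribed $\widehat\psi'+\widehat\psi\in L^2$ and prescribed $\widehat\psi(0)$. This problem has exactly one solution, so the index is $0$.
\end{proof}

\subsection{Continuation in the slope}
Parts (i)--(iii) of Theorem \ref{Main} will follow from the next statement.

\begin{proposition}\label{Prop}
There is a real analytic curve $s\mapsto\varphi_s\in X_e$, $s\in\R$, such that $\Phi(\varphi_s)=(0,s)$ and $\varphi_{-s}=-\varphi_s$. For $s>0$, $\varphi_s$ is positive and $x^2\varphi_s(x)\to\frac{2s}{\pi(1+s^2)}$ as $|x|\to\infty$.
\end{proposition}

Its proof uses three lemmas, established in Section \ref{SecQuant}.

\begin{lemma}\label{LemUniq}
Let $k$ be an odd nondecreasing profile. Then $d\Phi(\varphi)$ is injective, and $k$ is the only almost monotone profile with its slope.
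\end{lemma}

\begin{lemma}\label{LemFlat}
An odd nondecreasing profile of positive slope has $\varphi>0$ everywhere.
\end{lemma}

\begin{lemma}\label{LemApriori}
An odd nondecreasing profile of slope at most $S$ has $\|\varphi\|_X\le C(S)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Prop}]
Let $\Sigma\subset[0,\infty)$ be the set of slopes of odd nondecreasing profiles. It contains $0$.

We first show that $\Sigma$ is closed. Let $s_n\in\Sigma$ converge to $s$. By Lemma \ref{LemApriori} we may assume that $\varphi_n\rightharpoonup\varphi\ge0$ in $X_e$. Then $k_n\to k$ uniformly, $\cT_2[k_n]\varphi_n\rightharpoonup\cT_2[k]\varphi$ in $L^2$, and $u_n\to u$ locally uniformly. So \eqref{Eq} passes to the limit, and $s\in\Sigma$.

Now let $\bar s\in\Sigma$. By Lemmas \ref{LemFred} and \ref{LemUniq} and the inverse function theorem, the corresponding solution lies on an analytic curve $\varphi_s$ of solutions of \eqref{Phi}, defined for $s$ near $\bar s$. Put $\phi_s=\varphi_s/s$. If $\bar s=0$, this extends to $s=0$ by $\phi_0=d\Phi(0)^{-1}(0,1)=\frac2{\pi(1+x^2)}$. Together with Lemma \ref{LemFlat}, this shows that $\phi_{\bar s}>0$ in all cases.

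The map $s\mapsto\phi_s$ is continuous in $X$, and $\phi_s'$ is locally bounded in $X$ by Lemma \ref{LemReg}. So $\phi_s$ is continuous in $L^\infty$. To control the tail, we use $zT\psi=\frac1\pi\int\psi+T(z\psi)$ and
\[
\int_\R\frac{\varphi_s}{P^2}=\int_{-s}^s\frac{d\lambda}{(1+i\lambda)^2}=\frac{2s}{1+s^2}.
\]
Equation \eqref{Eq} becomes
\[
(x-u)\phi_s=\Re\Big[\frac{P^2}z\Big(\frac2{\pi(1+s^2)}+E_s\Big)\Big],\qquad E_s=T(zP^{-2}\phi_s).
\]
The function $E_s$ is continuous in $s$ with values in $L^2$, and locally bounded in $H^1$ by \eqref{DerT}. It is therefore continuous with values in $C_0(\R)$. As $x\to+\infty$, both $P$ and $z/x$ tend to $1+is$, while $u$ stays bounded. Hence
\[
x^2\phi_s(x)\longrightarrow\frac2{\pi(1+s^2)}\quad\text{as }|x|\to\infty,\text{ locally uniformly in }s.
\]
It follows that $\phi_s>0$ on $\R$ for $s$ near $\bar s$.

Thus $\Sigma$ is also open, and $\Sigma=[0,\infty)$. The local curves agree by Lemma \ref{LemUniq}. Since $\Phi$ is odd, the local curve at $0$ is odd in $s$, so the odd extension is analytic.
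\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(i)--(iii)]
Existence, positivity, the asymptotics and analyticity are given by Proposition \ref{Prop}, and smoothness by Lemma \ref{LemReg}. Uniqueness and (iii) are given by Lemma \ref{LemUniq}. That lemma and Lemma \ref{LemFred} show that $d\Phi(\varphi_s)$ is invertible, so the curve is open among odd profiles. It is closed because the slope is a continuous functional on $X$.
\end{proof}

\section{Quantitative analysis}\label{SecQuant}

\subsection{The energy identity}
For $k\in\cK$ and $g'\in H^1$, we define
\begin{align*}
\cA_kg(x)&=\lim_{R\to\infty}\frac1\pi\int_\R\p_x\Re\frac{g(x)-g(y)}{z(x)-z(y)}\,\chi_R(y)\,dy\\
&=-u(x)g'(x)-\frac1\pi\Re\,\mathrm{p.v.}\!\int_\R\frac{P(x)(g(x)-g(y))}{(z(x)-z(y))^2}\,dy.
\end{align*}
The first integrand is $O(|x-y|^{-1/2})$ near the diagonal, and the second is $O(|x-y|^{-3/2})$ at infinity. So the limit is locally uniform in $x$, and it depends continuously on $k\in\cK$. For $g\in H^1$ we also set
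\begin{equation}\label{DefQ}
Q_k(g)=\frac1{2\pi}\iint\frac{(g(x)-g(y))^2}{(x-y)^2}\cdot\frac{1-D^2+D(k(x)+k(y))}{(1+D^2)^2}\,dxdy.
\end{equation}

\begin{lemma}\label{LemEnergy}
Let $k\in\cK$, and let $g'\in\cK$ have slope $0$. Then $g'\in H^1$ and
\begin{equation}\label{Diff}
\|\cA_kg\|_2\le C(\|\varphi\|_X)\|g'\|_2,\qquad\cN(k+g')-\cN(k)=\p_x\int_0^1\cA_{k+\tau g'}g\,d\tau.
\end{equation}
If $g\in L^2$, then $\langle\cA_kg,g\rangle=-Q_k(g)$. If $k$ and $k+g'$ are profiles, then after adding a constant to $g$ we have $g\in L^2$ and
\begin{equation}\label{Energy}
\frac32\|g\|_2^2+\int_0^1Q_{k+\tau g'}(g)\,d\tau=0.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LemEnergy}]
Hardy's inequality gives $\|g'\|_2\le2\|xg''\|_2$. Integrating by parts in $y$,
\[
\cA_kg=-ug'-\Re\cT_1g'+\frac1\pi\Im\int_\R\frac{g(x)-g(y)}{z(x)-z(y)}\,\frac{P(x)\varphi(y)}{P(y)^2}\,dy.
\]
The last term is at most $C\|\varphi\|_1\mathsf Mg'(x)$, which proves the bound in \eqref{Diff}. The derivative of $B(x,y)$ with respect to $k$ in the direction $g'$ is $\p_x\Re\frac{g(x)-g(y)}{z(x)-z(y)}$. So the identity in \eqref{Diff} follows from \eqref{Ndiv}.

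Let $K=\Re\frac1{z(x)-z(y)}$. For $g\in C_c^\infty$, two integrations by parts in $x$ give
\begin{align*}
\pi\langle\cA_kg,g\rangle&=-\frac12\lim_{R\to\infty}\iint\p_x\big[(g(x)-g(y))^2\big]K\,\chi_R(x)\chi_R(y)\,dxdy\\
&=\frac12\iint(g(x)-g(y))^2\,\p_xK\,dxdy.
\end{align*}
Since $\p_xK=-\frac{1-D^2+2Dk(x)}{(x-y)^2(1+D^2)^2}$, symmetrizing gives $\langle\cA_kg,g\rangle=-Q_k(g)$. Both sides are continuous for the $H^1$ norm, so this extends by density.

If $k$ and $k+g'$ are profiles, then $xg''+w'=0$, where $w=\int_0^1\cA_{k+\tau g'}g\,d\tau\in L^2$. We add a constant to $g$ so that $g-xg'=w$. Since $g(x)/x\to0$ at infinity,
\[
g(x)=\int_1^\infty w(\lambda x)\,\lambda^{-2}\,d\lambda.
\]
Thus $g\in L^2$, and then $xg'\in L^2$. Pairing $g-xg'=w$ with $g$ gives \eqref{Energy}.
\end{proof}

The kernel in \eqref{DefQ} changes sign for steep corners. It regains a sign when each point is grouped with its mirror image.

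\begin{lemma}\label{LemQ}
If $k$ is almost monotone and $g\in H^1$ is even, then $Q_k(g)\ge0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LemQ}]
Let $L=\|k\|_\infty$, and let $\varepsilon$ be the supremum in \eqref{AM}, so that $2\varepsilon L\le1$. By oddness, $k\ge-\varepsilon/2$ on $(0,\infty)$. Fix $0<y<x$ and put
\[
p=k(x),\quad q=k(y),\quad D=D(x,y),\quad d=f(x)-f(y),\quad\nu=\frac{x-y}{x+y}.
\]
Then $D(x,-y)=\nu D$. The sum of the weights of $(g(x)-g(y))^2$ in \eqref{DefQ} at $(x,y)$ and at $(x,-y)$ is
\[
W=A_-\big(1-D^2+D(p+q)\big)+A_+\big(1-\nu^2D^2+\nu D(p-q)\big),\qquad A_\pm=\frac{(x\pm y)^2}{((x\pm y)^2+d^2)^2}.
\]
By symmetry it suffices to show that $W\ge0$. Note that $A_-\ge\nu^2A_+$.

If $D<0$, then $|D|\le\min\{\varepsilon/2,L\}$, and both brackets are at least $1-3|D|L\ge1/4$.

If $D\ge0$, then $2\varepsilon D\le1$. As $D$ is the average of $k$ over $(y,x)$, we have $p\ge D-\varepsilon$ and $-\varepsilon\le q\le D+\varepsilon$. Since $W$ is nondecreasing in $p$ and affine in $q$, it is enough to take $p=D-\varepsilon$ and the two extreme values of $q$. For $q=-\varepsilon$,
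\[
W=A_-(1-2\varepsilon D)+A_+\big(1+\nu(1-\nu)D^2\big)\ge0.
\]
For $q=D+\varepsilon$,
\[
W=A_-+(A_--\nu^2A_+)D^2+A_+(1-2\nu\varepsilon D)\ge0.\qedhere
\]
\end{proof}

\subsubsection{Proof of Lemma \ref{LemUniq}}
Let $k+g'$ be an almost monotone profile with the same slope $s$ as $k$. Then $g$ is even. Since $k$ is nondecreasing and $\|k\|_\infty=s\le\|k+g'\|_\infty$, every $k+\tau g'$ with $0\le\tau\le1$ is almost monotone. So $g=0$ by \eqref{Energy} and Lemma \ref{LemQ}.

If $d\Phi(\varphi)\psi=0$, then $\psi=g''$ with $g$ even and $g'\in\cK$ of slope $0$. Differentiating \eqref{Diff} gives $xg''+\p_x\cA_kg=0$. The argument that led to \eqref{Energy} now gives $\frac32\|g\|_2^2+Q_k(g)=0$, and hence $\psi=0$.\qed

\subsection{Absence of flat points}
The next lemma is a statement about convex curves. It does not use the profile equation.

\begin{lemma}\label{LemGeo}
Let $k\in C^3$ be odd, bounded, nondecreasing and nonzero. Assume that $\varphi(x_0)=0$ for some $x_0\ge0$. Put $p=k(x_0)$, $P_0=P(x_0)$, $z_0=z(x_0)$ and
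\begin{equation}\label{In}
I_n=\Re\int_\R\frac{P_0^{n+1}\varphi(y)}{P(y)^2(z(y)-z_0)^n}\,dy,\qquad n=1,2.
\end{equation}
If $p\le\sqrt3$, then $I_2>0$. If $p>\sqrt3$, then $x_0I_2>\sqrt{1+p^2}\,I_1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LemGeo}]
Write $t=y-x_0$, $\tau=|t|$ and $D=D(x_0,y)$. Since $\varphi$ has a minimum at $x_0$, we have $\varphi=O(t^2)$, and $k-p$ and $D-p$ are $O(\tau^3)$.

\emph{Step 1: two integrations by parts.} Let $\omega_n(D)=1-\Re\big(P_0^{n+1}(1+iD)^{-n}\big)$. Explicitly,
\[
\omega_1=\frac{(D-p)^2}{1+D^2},\qquad\omega_2=\frac{(D-p)^2(3+D^2+2pD)}{(1+D^2)^2}.
\]
The integrand of $I_n$ equals
\begin{equation}\label{IBP}
-\p_y\Im\frac{P_0^{n+1}}{P\,(z-z_0)^n}+\frac{\omega_n'(D)}{t^{n+1}},\qquad\text{where}\quad\frac{\omega_n'(D)}{t^{n+1}}=-n\Im\frac{P_0^{n+1}}{(z-z_0)^{n+1}}.
\end{equation}
The quantity under $\p_y$ tends to $0$ at $x_0$ and at $\pm\infty$, and the other term is integrable.

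Let $\ell=t(k(y)-D)$. Then $\p_y\ell=t\varphi$ and $\p_yD=\ell/t^2$. So on each side of $x_0$, $\ell$ is a nonnegative nondecreasing function of $\tau$. It vanishes exactly on an interval $[0,\tau_0]$, possibly a point or the whole half-line, and there $D=p$ and $\omega_n'(D)=0$. For $\tau>\tau_0$,
\begin{equation}\label{Forms}
\frac{\omega_2'(D)}{t^3}=\frac1{\tau\ell}\,\frac{d\omega_2}{d\tau},\qquad\frac{\omega_1'(D)}{t^2}=\frac{\sgn t}\ell\,\frac{d\omega_1}{d\tau}.
\end{equation}
We shall use the following fact. If $\beta\ge0$ is $C^1$ and nonincreasing on $(\tau_0,\tau_1]$, $\omega(\tau_0)=0$, and $\beta\omega'$ is integrable, then
\begin{equation}\label{Abel}
\int_{\tau_0}^{\tau_1}\beta\,d\omega=\beta(\tau_1)\omega(\tau_1)+\int_{\tau_0}^{\tau_1}\omega\,|\beta'|\,d\tau.
\end{equation}
Indeed, there is no boundary term at $\tau_0$, because $|\beta\omega|(\tau)\le\int_{\tau_0}^\tau\beta|\omega'|$.

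If $p\le\sqrt3$, then $3+D^2+2pD\ge(D+p)^2$. So $\omega_2$ is positive except for at most two values of $D$. Apply \eqref{Abel} with $\beta=1/(\tau\ell)$ on both sides of $x_0$. On at least one side $\tau_0$ is finite, and beyond it $\beta$ and $D$ are strictly monotone. Hence $I_2>0$.

From now on $p>\sqrt3$. Then $x_0>0$, and we rescale so that $x_0=1$. Let $\theta_0=\arccot p\in(0,\pi/6)$, so that $|P_0|=1/\sin\theta_0$. We must show that
\[
J:=\sin^3\theta_0\,I_2-\sin^2\theta_0\,I_1>0.
\]
We split $J=J_0+J_++J_-$, according to the regions $|y|<1$, $y>1$ and $y<-1$ in \eqref{In}.

\emph{Step 2: the region $|y|<1$.} Here $0\le D\le p$, so $\omega_1,\omega_2\ge0$. At $y=-1$ we have $\tau=2$, $D=0$ and $\ell=2p$. The total derivative in \eqref{IBP} contributes $\Im\big(P_0^{n+1}/((-2)^n\overline{P_0})\big)$. By \eqref{Abel} with $\beta=1/\ell$, the contribution of this region to $-I_1$ is at least
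\[
\frac{3p-p^3}{2(1+p^2)}+\frac{\omega_1(0)}{2p}=\frac{2p}{1+p^2}.
\]
For $I_2$ we take $\beta=\frac1{\tau\ell}-\frac{p+D}{4p^2}$. It vanishes at $\tau=2$, and $\beta'\le-\frac1{\tau^2\ell}+\frac\ell{4p^2\tau^2}\le0$ because $\ell\le2p$. So $\int\beta\,d\omega_2\ge0$. Using $\omega_2(0)=3p^2$ and $\int_0^p\omega_2\,dD=p^3$, we find that the contribution to $I_2$ is at least
\[
\frac{p(1-p^2)}{1+p^2}+\int_p^0\frac{p+D}{4p^2}\,\omega_2'(D)\,dD=\frac{p(1-p^2)}{1+p^2}+p=\frac{2p}{1+p^2}.
\]
Now $\frac{2p}{1+p^2}=\sin2\theta_0$. For $\theta_0\le\pi/6$ we have $\cos\theta_0(1+\sin\theta_0)\ge1$ and $\sin\theta_0\ge3\theta_0/\pi$. Therefore
\begin{equation}\label{J0}
J_0\ge\sin2\theta_0\,\sin^2\theta_0\,(1+\sin\theta_0)\ge2\sin^3\theta_0\ge\frac{54}{\pi^3}\theta_0^3.
\end{equation}

\emph{Step 3: the region $y>1$.} For $y>1$, let
\[
\theta=\arccot k(y),\qquad\eta=\theta_0-\theta,\qquad\rho=|z(-y)-z_0|,\qquad z(y)-z_0=(\sigma+i\xi)\frac{P_0}{|P_0|}.
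\]
The turning angle $\eta\in[0,\theta_0)$ is nondecreasing, and $d\xi/d\sigma=\tan\eta$. So $0\le\xi\le\sigma\tan\eta\le\sigma/\sqrt3$, which gives $3\sigma^2-\xi^2\ge2(\sigma^2+\xi^2)$. By \eqref{IBP},
\[
J_+=\int_1^\infty\frac{2\xi}{(\sigma^2+\xi^2)^2}\Big(\frac{3\sigma^2-\xi^2}{\sigma^2+\xi^2}-\sigma\Big)dy\ge-\int_1^\infty\frac{2\xi\,(\sigma-2)_+}{\sigma^4}\,dy.
\]
The Jacobian $dy/d\sigma=\sin\theta_0(1-p\tan\eta)$ is nonincreasing. It is at most $\theta_0\cos^3\eta$, because $1-\sqrt3\,\eta\le1-\frac32\eta^2\le\cos^3\eta$. We insert $\xi(\lambda)=\int_0^\lambda(\lambda-\sigma)\sec^2\eta\,d\eta(\sigma)$ and use Fubini's theorem to get
\[
J_+\ge-\theta_0\int N(\sigma)\cos\eta\,d\eta,\qquad N(\sigma)=\int_\sigma^\infty\frac{2(\lambda-\sigma)(\lambda-2)_+}{\lambda^4}\,d\lambda.
\]
We compute $N=\frac12-\frac\sigma{12}$ for $\sigma\le2$, and $N=\frac1\sigma-\frac2{3\sigma^2}$ for $\sigma\ge2$. In both cases $(\sigma+2)N\le\frac43$. By symmetry, $\rho=|z(y)-z(-1)|\le|z(y)-z_0|+2\le(\sigma+2)\sec\eta$. Hence
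\begin{equation}\label{Jplus}
J_+\ge-\frac43\theta_0\int\frac{d\eta}\rho.
\end{equation}

\emph{Step 4: the mirror region.} We parametrize it by $-y$ with $y>1$, and keep the notation of Step 3. Write $z(-y)-z_0=i\rho e^{i\gamma}$. Then $0<\gamma\le\pi/2$ and $\rho\sin\gamma=y+1\ge2$. We have $P_0/|P_0|=ie^{-i\theta_0}$ and $P(-y)^{-2}\varphi(y)\,dy=-e^{-2i\theta}d\eta$. With $a=2\theta_0+2\theta\in[2\theta_0,4\theta_0]$, \eqref{In} gives
\[
J_-=\int G\,\frac{d\eta}\rho,\qquad G=\sin(\gamma+a)-\frac{\sin(2\gamma+a+\theta_0)}\rho.
\]
We claim that
\begin{equation}\label{Gmin}
G\ge\min\big\{\sin a,\ \cos a,\ \tfrac12\cos\tfrac a2\big\}.
\end{equation}
If $2\gamma+a\ge\pi$, then $2\gamma+a+\theta_0\in[\pi,2\pi]$ and $\frac\pi2\le\gamma+a\le\frac\pi2+a\le\frac{7\pi}6$. So $G\ge\sin(\gamma+a)\ge\cos a$.

Otherwise we use $G\ge G_0(\gamma):=\sin(\gamma+a)-\frac12\sin\gamma$. On $[0,\frac{\pi-a}2]$ we have $\sin(\gamma+a)\ge\sin\gamma$. So $G_0''=-G_0\le0$ there, and $G_0$ is at least the smaller of its endpoint values, which are $\sin a$ and $\frac12\cos\frac a2$. This proves \eqref{Gmin}.

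Let $v=\frac43\theta_0+\frac34a=\frac{17}6\theta_0+\frac32\theta$, and note that $a\le v$ and $\frac43\theta_0\le\frac v2$. Since $2\theta_0\le a\le4\theta_0\le\frac{2\pi}3$, we have
\begin{gather*}
\sin a\ge\sin2\theta_0\ge\frac43\theta_0,\qquad\cos a\ge1-\frac34a=\frac43\theta_0+1-v\ge\frac43\theta_0-\frac{v^2}4,\\
\frac12\cos\frac a2\ge\frac12-\frac{v^2}{16}\ge\frac v2-\frac{v^2}4\ge\frac43\theta_0-\frac{v^2}4.
\end{gather*}
(The function $\cos a-1+\frac34a$ vanishes at $0$, is concave on $[0,\frac\pi2]$, decreases on $[\frac\pi2,\frac{2\pi}3]$ and is positive at $\frac{2\pi}3$.) Thus $G\ge\frac43\theta_0-\frac{v^2}4$. With \eqref{Jplus} and $\rho\ge2$, this yields
\[
J_++J_-\ge-\frac18\int_0^{\theta_0}\Big(\frac{17}6\theta_0+\frac32\theta\Big)^2d\theta=-\frac{469}{288}\theta_0^3.
\]
Since $\frac{469}{288}<1.7<\frac{54}{\pi^3}$, \eqref{J0} gives $J>0$.
\end{proof}

\subsubsection{Proof of Lemma \ref{LemFlat}}
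The profile is smooth by Lemma \ref{LemReg}. Suppose that $\varphi(x_0)=0$, where we may take $x_0\ge0$. Then $\varphi'(x_0)=0$ too. By \eqref{Eq}, $\Re\cT_2\varphi$ and its derivative both vanish at $x_0$. By \eqref{DerT} and an integration by parts, these two numbers are $-I_1/\pi$ and $-I_2/\pi$. This contradicts Lemma \ref{LemGeo}.\qed

\subsection{The a priori bound}
We now prove Lemma \ref{LemApriori}. Constants depend only on $S$. Monotonicity gives $\|k\|_\infty\le S$, $\|\varphi\|_1\le2S$ and $B\ge0$.

\subsubsection{A modulus of continuity}
Fix $x\ge0$ and let $\rho=\max\{1,x\}$. For $0\le x'\le\rho$, put $m(x')=\int_{|y|<2\rho}B(x',y)\,dy$. For $y\ge2\rho$, the identity $z(-y)=-\overline{z(y)}$ gives
\[
B(x',y)+B(x',-y)=\frac{2f(y)}{|z(y)|^2}+O(\rho y^{-2}),
\]
and the main term does not depend on $x'$. We integrate \eqref{Profile} from $x'$ to $x$ using \eqref{Ndiv}, and obtain
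\[
m(x)\le m(x')+C-\pi\int_{x'}^xt\varphi(t)\,dt\le m(x')+C.
\]
In the last step we used that $x'>x$ is possible only when $\rho=1$. By \eqref{DefuB} and Fubini's theorem, for $0<r<e^{-2}$,
\[
m(x')\le\int_{|t|<2\rho}\varphi(t)\log\frac{3\rho}{|t-x'|}\,dt,\qquad m(x)\ge\frac{\log(1/r)-1}{1+S^2}\int_{x-r}^{x+r}\varphi.
\]
The average of the first bound over $x'\in[0,\rho]$ is at most $C$. Hence $m(x)\le C$ and
\begin{equation}\label{Modulus}
\mu(r)\le\frac C{\log(1/r)}.
\end{equation}

\subsubsection{Proof of Lemma \ref{LemApriori}}
We apply \eqref{Comm} to $\varphi$, for which $b\varphi-H\varphi=\cR_2\varphi$. By \eqref{bprime}, \eqref{Ncauchy} and \eqref{Eq}, we have $|b'|\le C+w$, where $w=C|\cT_2\varphi|$ satisfies $\|w\|_2\le C\|\varphi\|_2$.

The constant contributes at most $C$ to the double integral in \eqref{Comm}. On $|x-y|\ge r$, $w$ contributes at most $Cr^{-1/2}\|w\|_2$. On $|x-y|<r$ it contributes at most
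\[
C\int_\R w(t)\iint_{\substack{y<t<x\\x-y<r}}\frac{\varphi(x)\varphi(y)}{x-y}\,dxdy\,dt\le C\mu(r)\int_\R w\,\mathsf M\varphi\le C\mu(r)\|\varphi\|_2^2.
\]
Here we integrated first in whichever of $x,y$ is closer to $t$. Together with \eqref{Rbound}, this gives
\[
\|b\varphi\|_2^2+\|\varphi\|_2^2\le C\mu(r)\|\varphi\|_2^2+Cr^{-\frac12}\|\varphi\|_2+Cr^{-1}.
\]
By \eqref{Modulus} we can choose $r=r(S)$ with $C\mu(r)\le1/2$. Then $\|\varphi\|_2+\|(x-u)\varphi\|_2\le C$. Since $|u(x)|\le|x|^{1/2}\|u'\|_2\le C|x|^{1/2}$, we conclude that $\|\varphi\|_X\le C$.\qed

\section{Small slopes and stability}\label{SecLast}

\begin{proof}[Proof of Theorem \ref{Main}(iv)]
Let $k=k_s$, and let $k+g'$ be any profile of slope $s$, with $g$ normalized as in \eqref{Energy}. We use the coordinates $x=m+\alpha/2$, $y=m-\alpha/2$, and put
\[
e=\frac{g(x)-g(y)}\alpha,\qquad c=\alpha\p_\alpha D=\frac{k(x)+k(y)}2-D,
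\]
where $D$ is associated with $k$. Let $\Theta(D,e)=\int_0^e(\arctan(D+\lambda)-\arctan D)\,d\lambda$.

The integrand in \eqref{DefQ} for $k+\tau g'$ is $e^2(1-\alpha\p_\alpha)F(D+\tau e)$. We integrate by parts in $\alpha$, integrate in $\tau$, and integrate by parts in $\alpha$ again. The boundary terms are $O(\alpha e^2)$ and vanish. This gives
\[
\int_0^1Q_{k+\tau g'}(g)\,d\tau=\frac1\pi\iint\Theta_e\,(e+\alpha\p_\alpha e)\,d\alpha\,dm=\frac1\pi\iint\big(e\Theta_e-\Theta-c\,\Theta_D\big)\,d\alpha\,dm.
\]
Since $\Theta$ is convex in $e$ and vanishes at $e=0$, we have $e\Theta_e-\Theta\ge0$. Since $|F'|\le1$, we have $|\Theta_D|\le e^2/2$.

For $s\le1$, Proposition \ref{Prop} and Lemma \ref{LemReg} give $\|k\|_\infty+\|k''\|_\infty\le Cs$. So $|c|\le Cs\min\{\alpha^2,1\}$, and \eqref{Energy} yields
\[
\frac32\|g\|_2^2\le Cs\iint(g(x)-g(y))^2\min\{1,|x-y|^{-2}\}\,dxdy\le Cs\|g\|_2^2.
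\]
The constant is absolute, so $g=0$ when $s$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Stab}]
At each time $g$ is even, and $h$ has slope $s$ because $g\in L^2$. By \eqref{Diff}, the function $\p_tg-\int_0^1\cA_{h_s+\tau\p_xg}\,g\,d\tau$ is constant in $x$. It lies in $L^2$, so it vanishes. As in the proof of Lemma \ref{LemUniq}, each $h_s+\tau\p_xg$ is almost monotone. Lemmas \ref{LemEnergy} and \ref{LemQ} then give
\[
\frac12\frac d{dt}\|g\|_2^2=-\int_0^1Q_{h_s+\tau\p_xg}(g)\,d\tau\le0.
\]
The remaining statements follow, since $\|t^{-1}g(t\,\cdot,t)\|_2=t^{-3/2}\|g(t)\|_2$.
\end{proof}

\end{document}
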